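\documentclass[twoside]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\def\RR{\mathbb R}
\def\CC{\mathbb C}
\def\ls{\lesssim}
\def\Inf{\mathsf{Inf}}
\def\Var{\mathsf{Var}}
\def\cP{\mathcal P}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Bounded independence fools Lipschitz functions\\ of polynomials at the optimal rate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
In derandomization, hardness of approximation and numerical integration, one often replaces independent variables by $k$-wise independent ones, and needs the distribution of a polynomial $p$ of degree $d$ to survive the replacement. We determine how much this distribution can change. If $p$ has variance one and $k\ge Cd\log^2(2d)$, then the expectation of every $1$-Lipschitz function of $p$ changes by at most $C\sqrt{d/k}$, and this order is attained on the Boolean cube. The constant $C$ is absolute, and the estimate holds on every product probability space. Thus $O(d/\epsilon^2+d\log^2(2d))$-wise independence gives error $\epsilon$, which is optimal whenever $\epsilon\le1/\log(2d)$. To our knowledge, no bound polynomial in $d$ was known on the cube. As a consequence, the seed length $\widetilde O(d^2/\epsilon^2)\log n$ of the Kane--Meka generator is reduced to one that is nearly linear in $d$. We also obtain the optimal rate for test functions of every smoothness order in $(0,2)$. The proof constructs an operator onto low degree polynomials that almost commutes with multiplication by $p$.
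\end{abstract}

\noindent\textbf{AMS Classification 2020:} 41A25, 41A63, 60E15, 68Q87.

\section{Introduction}\label{sec:intro}

A $k$-wise independent distribution gives the correct expectation to every polynomial of degree at most $k$. What one usually needs, however, is the expectation of $F(p)$, where $p$ is a polynomial and $F$ is not. Here are three instances.
\begin{enumerate}
\item In pseudorandomness, one wants to generate $n$ bits from a short seed so that each low degree polynomial of these bits has nearly the right distribution \cite{MZ,KM}. Bounded independence is the simplest candidate.
\item In hardness of approximation, the long code can be replaced by a much shorter Reed--Muller code. The analysis needs an invariance principle for Lipschitz functions of polynomials of a random codeword \cite{BGHMRS,KM}. The degree grows in this application, so the dependence on the degree is the main concern.
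\item In numerical integration and experimental design, a $k$-wise independent distribution is a positive quadrature formula, or an orthogonal array. One would like to know how well it reproduces the distribution of a response with interactions of order $d$.
\end{enumerate}

The question common to these settings is how large $k$ must be, in terms of the degree $d$ and the error $\epsilon$, when $F$ is $1$-Lipschitz and $p$ has variance one. We show that the answer $k(d,\epsilon)$ satisfies
\begin{equation}\label{eq:headline}
\frac{d}{32\epsilon^2}\le k(d,\epsilon)\le C\left(\frac d{\epsilon^2}+d\log^2(2d)\right).
\end{equation}
This settles the question up to an absolute constant for all $\epsilon\le1/\log(2d)$. For larger $\epsilon$, a factor of order at most $\log^2(2d)$ remains between the two bounds.

Section~\ref{sec:related} describes earlier work. In Section~\ref{sec:problem} we state the problem precisely and convert it into a problem of approximate division by $p$. The operator that performs this division is defined in Section~\ref{sec:prep}, after the necessary background. The main theorems are in Section~\ref{sec:main}, and Section~\ref{sec:example} applies them to pseudorandom generators. The proofs occupy Section~\ref{sec:proofs}. They are written for finite spaces, and Appendix~\ref{sec:appendix} removes this restriction.

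\section{Related work}\label{sec:related}

Most of the literature on bounded independence and polynomials concerns threshold functions, where $F$ is the indicator of a half-line. On the Boolean cube, Diakonikolas, Gopalan, Jaiswal, Servedio and Viola \cite{DGJSV} proved that $k=\widetilde O(\epsilon^{-2})$ suffices for $d=1$. Diakonikolas, Kane and Nelson \cite{DKN} obtained $k=\widetilde O(\epsilon^{-9})$ for $d=2$. For Gaussian variables and arbitrary $d$, Kane \cite{Kane} obtained $k=O_d(\epsilon^{-2^{O(d)}})$.

Lipschitz functions of polynomials on the cube were treated by Barak, Gopalan, H{\aa}stad, Meka, Raghavendra and Steurer \cite{BGHMRS}, using the hashing generator of Meka and Zuckerman \cite{MZ}. Their bounds are exponential in $d$. Kane and Meka \cite{KM} obtained a generator with seed length $\widetilde O(d^2/\epsilon^2)\log n$, which is the best bound known to us. These results use the block structure of particular generators, and do not apply to an arbitrary $k$-wise independent distribution.

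The closest work in method is the recent paper of Diakonikolas and Kane \cite{DK}. They prove that $k=\widetilde O(d^2/\epsilon^2)$ suffices for threshold functions of Gaussian variables, and sketch the refinement $k=O(d^2\log^2(2d)/\epsilon^2)$. Integrating over the threshold and using Chebyshev's inequality, one gets $k=\widetilde O(d^2/\epsilon^4)$ for Lipschitz functions in the Gaussian case. The factor $d^2$ is necessary for threshold functions (see \cite{DK}), so this route cannot lead to \eqref{eq:headline}. Their proof relies on Gaussian anticoncentration and on finite propagation speed for the Ornstein--Uhlenbeck wave equation. Both fail on the cube.

Two devices used below appear in \cite{DK}: producing low degree polynomials by a compactly supported spectral multiplier, and collecting all derivatives of $p$ in one vector with geometric weights. In place of finite propagation speed we use a weighted resolvent estimate of the type due to Combes and Thomas \cite{CT} and Davies \cite{Davies}. The identity \eqref{eq:weyl} belongs to the theory of Weyl circles in the classical moment problem \cite{Akhiezer}. Mhaskar \cite{Mhaskar} controls the dependence on the dimension of approximation on the sphere by using kernels that are products of factors with separate roles, and by passing to a quadrature measure only through $L^2$ norms. We use both of these principles.

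\section{Functions of polynomials under bounded independence}\label{sec:problem}

Section~\ref{sec:elementary} explains why the obvious approach fails. The problem is stated in Section~\ref{sec:formulation} and transformed in Section~\ref{sec:transform}. Section~\ref{sec:contrib} lists what is new.

\subsection{An elementary example}\label{sec:elementary}

Suppose first that $|p|\le1$ everywhere. By Jackson's theorem, a $1$-Lipschitz function $F$ is within $O(d/k)$ on $[-1,1]$ of a polynomial $Q$ of degree at most $k/d$. Since $Q(p)$ has degree at most $k$, its expectation is unchanged, and the error is $O(d/k)$.

If only the variance of $p$ is bounded, this argument breaks down. It uses nothing but the moments of $p$, and these need not determine the distribution of $p$. For instance, the law of the cube of a Gaussian variable is not determined by its moments \cite{Berg}. For $d\ge3$ we must therefore use polynomials in the underlying variables that are not polynomials in $p$.

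\subsection{Problem formulation}\label{sec:formulation}

Let $(\Omega,\mu)=\prod_{i=1}^n(\Omega_i,\mu_i)$ be a product of probability spaces. The symbols $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to the complex space $L^2(\mu)$, and $\|\cdot\|$ also denotes the operator norm there. For real $m\ge0$, let $\Pi_m$ be the space of sums
$$
f(x)=\sum_{S\subset\{1,\dots,n\},\ |S|\le m}f_S\big((x_i)_{i\in S}\big),\qquad f_S\in L^2 .
$$
We call these polynomials of degree at most $m$. On the cube $\{-1,1\}^n$ this is the usual notion. For Gaussian variables, $\Pi_m$ contains the algebraic polynomials of degree at most $m$.

\begin{definition}
A probability measure $\nu$ on $\Omega$ is \textbf{$k$-wise independent} if $\nu$ and $\mu$ have the same marginal on every set of at most $k$ coordinates.
\end{definition}

For such a measure,
\begin{equation}\label{eq:quadrature}
\int f\,d\nu=\int f\,d\mu\quad(f\in\Pi_k),\qquad\qquad \int|f|^2d\nu=\|f\|^2\quad(f\in\Pi_{k/2}).
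\end{equation}
Throughout, $d\ge1$ is an integer and $p\in\Pi_d$ is real valued. If $k\ge2d$, then \eqref{eq:quadrature} shows that two representations of $p$ agree $\nu$-almost everywhere. We write
$$
\Delta(F;p,\nu)=\left|\int F(p)\,d\nu-\int F(p)\,d\mu\right|,\qquad
\mathcal W(p,\nu)=\sup_{F\ 1\text{-Lipschitz}}\Delta(F;p,\nu).
$$
Thus $\mathcal W(p,\nu)$ is the Wasserstein distance between the laws of $p$ under $\nu$ and under $\mu$. For $0<\epsilon<1$, let $k(d,\epsilon)$ be the least integer $k\ge2d$ such that $\mathcal W(p,\nu)\le\epsilon$ for every product space, every $k$-wise independent $\nu$, and every real $p\in\Pi_d$ with $\Var(p)\le1$. The problem is to find the order of $k(d,\epsilon)$.

\subsection{A transformation}\label{sec:transform}

We begin with the test functions $t\mapsto1/(t-z)$, $\im z>0$, on a finite space $\Omega$. For any function $g$, put $q=1-(p-z)g$. Since $(p-z)g(1+q)=1-q^2$,
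\begin{equation}\label{eq:weyl}
\frac1{p-z}=g(1+q)+\frac{q^2}{p-z}.
\end{equation}
If $g,q\in\Pi_{k/2}$, the first term on the right lies in $\Pi_k$, and \eqref{eq:quadrature} gives
\begin{equation}\label{eq:weylbound}
\left|\int\frac{d\nu}{p-z}-\int\frac{d\mu}{p-z}\right|\le\frac{2\|q\|^2}{\im z}.
\end{equation}
The measure $\nu$ no longer appears on the right. We will take $g=Wu$, where $u=1/(p-z)$ and $W$ is a linear operator with values in $\Pi_{k/4}$ and $W1=1$. Then
\begin{equation}\label{eq:residual}
q=W\big((p-z)u\big)-(p-z)Wu=W(pu)-pWu .
\end{equation}
So it is enough to find such an operator that almost commutes with multiplication by $p$.

\subsection{Contributions of this paper}\label{sec:contrib}

\begin{enumerate}
\item For $k\ge Cd\log^2(2d)$, we show that the worst value of $\mathcal W(p,\nu)$ has the exact order $\sqrt{d/k}$, jointly in $d$ and $k$.
\item The constants do not depend on $n$ or on the marginals. We assume no hypercontractivity, no anticoncentration, no bound on individual influences, and no moment of $p$ beyond the second.
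\item The error is governed by the total influence of $p$, which may be much smaller than $d\,\Var(p)$. The rate is optimal for each order of smoothness $r\in(0,2)$ of the test function.
\item We obtain a generator for Lipschitz functions of polynomials whose seed length is nearly linear in $d$.
\end{enumerate}

\section{Preparatory material}\label{sec:prep}

Section~\ref{sec:hoeffding} recalls the decomposition of $L^2(\mu)$ by degree, and Section~\ref{sec:gradient} the associated gradient. Our operator is introduced in Section~\ref{sec:kernels}.

\subsection{Decomposition by degree}\label{sec:hoeffding}

For the following facts, see \cite[Chapter~8]{OD}. Let $E_i$ denote integration in the $i$-th variable. These operators are commuting orthogonal projections, so
$$
L=\sum_{i=1}^n(I-E_i)=\sum_{m\ge0}mP_m ,
$$
where the $P_m$ are mutually orthogonal projections with sum $I$, and $P_m=0$ for $m>n$. The range of $P_0+\dots+P_m$ is $\Pi_m$. The \textbf{total influence} of $f$ is $\Inf(f)=\langle Lf,f\rangle$, and
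\begin{equation}\label{eq:bernstein}
\Inf(f)\le d\,\Var(f)\le d\|f\|^2,\qquad f\in\Pi_d .
\end{equation}

In the rest of this section, $\Omega$ is finite and every point has positive mass. We identify a function with the operator of multiplication by it, and write $[S,T]=ST-TS$. From $p\,\Pi_m\subset\Pi_{m+d}$ and the self-adjointness of $p$ we get
\begin{equation}\label{eq:band}
P_\ell\,p\,P_m=0,\qquad|\ell-m|>d .
\end{equation}

\subsection{The discrete gradient}\label{sec:gradient}

For a pair $e=(i,t)$ with $t\in\Omega_i$, let $x^e$ be the point $x$ with its $i$-th coordinate replaced by $t$. Put
$$
D_ef(x)=\sqrt{\mu_i(t)/2}\,\big(f(x^e)-f(x)\big),\qquad|\nabla f|^2=\sum_e|D_ef|^2 .
$$
Each $D_e$ maps $\Pi_d$ into itself. Let $\gamma$ be the measure on $\Omega\times\Omega$ obtained by placing the mass $\mu(x)\mu_i(t)/2$ at $(x,x^e)$, for all $x$ and $e=(i,t)$. It is invariant under $(x,y)\mapsto(y,x)$. With $\delta f(x,y)=f(y)-f(x)$,
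\begin{equation}\label{eq:dirichlet}
\langle Lf,g\rangle=\int\delta f\,\overline{\delta g}\,d\gamma,\qquad
\int|g(x)|^2|\delta f|^2d\gamma=\int|g(y)|^2|\delta f|^2d\gamma=\int|g|^2|\nabla f|^2d\mu .
\end{equation}
In particular, $\|\nabla f\|^2:=\int|\nabla f|^2d\mu=\Inf(f)$.

\subsection{Multipliers and operators}\label{sec:kernels}

Set
\begin{equation}\label{eq:B}
b=\sqrt{2d},\qquad B=12b .
\end{equation}
For $R\ge B$ we define an even entire function and an operator by
\begin{equation}\label{eq:Psi}
\Psi_R(\xi)=\left(1-\frac{\xi^2}{R^2}\right)^2\exp\left(-\frac{\cosh(\xi/B)-1}{\cosh(R/B)}\right),
\qquad
W_R=\sum_{0\le m\le4R^2}\Psi_R(\sqrt m)P_m .
\end{equation}
Then $W_R1=1$, and $W_R$ takes values in $\Pi_{4R^2}$. The first factor of $\Psi_R$ is responsible for the order $1/R$ in the next theorem. The second decays so fast beyond $R$ that cutting off the sum at $4R^2$ does no harm.

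\medskip
\noindent\textbf{Constant convention.} \emph{We write $X\ls Y$ if $X\le CY$ for an absolute constant $C$. The constants $C,C_0,C_1,C_2$ are absolute as well. Logarithms are natural unless a base is shown.}

\begin{theorem}\label{theo:commutator}
There is a constant $C_1\ge4$ with the following property. Let $\Omega$ be finite, and let $p\in\Pi_d$ be real and nonconstant. Then there is a function $w>0$ with $\|w\|^2\le3\,\Inf(p)$ such that, for all $R\ge C_1B\log(2d)$ and all $u:\Omega\to\CC$,
\begin{equation}\label{eq:commutator}
\|pW_Ru-W_R(pu)\|\ls\frac1R\,\|wu\| .
\end{equation}
\end{theorem}

\section{Main results}\label{sec:main}

In this section $(\Omega,\mu)$ is an arbitrary product of $n$ probability spaces. We measure the smoothness of a test function by its second differences.

\begin{definition}\label{def:smooth}
Let $0<r<2$. The class $\Lambda_r$ consists of the continuous functions $F:\RR\to\RR$ of at most quadratic growth for which
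$$
|F|_r=\sup_{t\in\RR,\ h\ne0}\frac{|F(t+h)-2F(t)+F(t-h)|}{|h|^r}<\infty .
$$
\end{definition}

A $1$-Lipschitz function has $|F|_1\le2$, and $t\mapsto|t|^r$ belongs to $\Lambda_r$.

\begin{theorem}\label{theo:main}
There is a constant $C_0$ with the following property. Let $p\in\Pi_d$ be real, let $k\ge C_0d\log^2(2d)$, and let $\nu$ be $k$-wise independent. Then for $0<r<2$ and $F\in\Lambda_r$,
\begin{equation}\label{eq:main}
\Delta(F;p,\nu)\ls\frac{|F|_r}{2-r}\left(\frac{\Inf(p)}k\right)^{r/2}.
\end{equation}
In particular,
\begin{equation}\label{eq:wasserstein}
\mathcal W(p,\nu)\ls\sqrt{\frac{\Inf(p)}k}\le\sqrt{\frac{d\,\Var(p)}k}.
\end{equation}
\end{theorem}

The familiar parity construction shows that these rates cannot be improved, even on the cube.

\begin{theorem}\label{theo:lower}
Let $k\ge d$, $n\ge k+d$, and let $\mu$ be uniform on $\{-1,1\}^n$. There are a real $p\in\Pi_d$ with $\Var(p)=1$ and $\Inf(p)=d$, and a $k$-wise independent $\nu$, such that for each $r\in(0,2)$ some $F\in\Lambda_r$ with $|F|_r\le1$ satisfies
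$$
\Delta(F;p,\nu)\ge\frac14\left(\frac d{2k}\right)^{r/2}.
$$
For $r=1$, this $F$ is $1$-Lipschitz.
\end{theorem}

Taking $r=1$ in the two theorems gives the following.

\begin{cor}\label{cor:k}
The estimates \eqref{eq:headline} hold for all $d\ge1$ and $0<\epsilon<1$. In particular, $k(d,\epsilon)$ has the exact order $d/\epsilon^2$ for $\epsilon\le1/\log(2d)$. The same is true if only Boolean cubes are admitted in the definition of $k(d,\epsilon)$.
\end{cor}

\begin{rem}
On the line, the Wasserstein distance is the $L^1$ distance between distribution functions. So for $\Var(p)=1$, \eqref{eq:wasserstein} gives
$$
\int_\RR\big|\nu(p>t)-\mu(p>t)\big|\,dt\ls\sqrt{d/k}.
$$
A single threshold can require $k$ of order $d^2$, but in this integrated sense a nearly linear $k$ is enough. The theorem does not give a bound at a prescribed threshold without an anticoncentration assumption.
\end{rem}

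\begin{rem}
The logarithm is needed at one place only, the estimate \eqref{eq:tail} for the terms omitted from $W_R$. We do not know whether $k\ge C_0d$ suffices in Theorem~\ref{theo:main}.
\end{rem}

\section{An example}\label{sec:example}

We now specialize to the uniform measure on $\{-1,1\}^n$, which is the setting of \cite{KM}. A map $\mathcal G:\{0,1\}^s\to\{-1,1\}^n$ is an \textbf{$\epsilon$-generator for degree $d$} with seed length $s$ if the law $\nu$ of its output on a uniform seed satisfies $\mathcal W(p,\nu)\le\epsilon$ for all real $p\in\Pi_d$ with $\Var(p)\le1$.

\begin{theorem}\label{theo:prg}
Let $n\ge2$, $1\le d\le n$ and $0<\epsilon<1$.\\
{\rm (a)} There is an explicit $\epsilon$-generator for degree $d$ with
$$
s\ls\left(\frac d{\epsilon^2}+d\log^2(2d)\right)\log n .
$$
{\rm (b)} If $\epsilon\le2/5$, then every $\epsilon$-generator for degree $d$ has $s\ge d\log_2(n/d)-1$.
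\end{theorem}

For fixed $\epsilon\le2/5$ and $d\le\sqrt n$, the seed length in (a) is thus optimal up to a factor $O(\log^2(2d))$.

\begin{rem}
Let $1\le\ell<m$ and $n=2^m$. The Reed--Muller code of order $\ell$ and length $n$ has dual distance $2^{\ell+1}$, so a uniform codeword is $(2^{\ell+1}-1)$-wise independent \cite{MS}. By Theorem~\ref{theo:main}, it reproduces the law of every polynomial of degree $d$ and variance one with Wasserstein error $\ls\sqrt{d/2^\ell}$, for $d$ up to a constant multiple of $2^\ell/\ell^2$. This range is nearly the largest possible, since some monomial of degree $2^{\ell+1}$ is constant on the code.
\end{rem}

\section{Proofs}\label{sec:proofs}

The main work is the proof of Theorem~\ref{theo:commutator}. In Section~\ref{sec:resolvent} we construct the weight $w$ and estimate the commutator of $p$ with the resolvent of $L$. In Section~\ref{sec:multiplier} we pass from the resolvent to other functions of $L$. The theorems are deduced in Section~\ref{sec:mainproofs}.

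In Sections~\ref{sec:resolvent} and \ref{sec:multiplier}, $\Omega$ is finite, every point has positive mass, and $p\in\Pi_d$ is real and nonconstant.

\subsection{Estimates on the resolvent}\label{sec:resolvent}

The first lemma gives a majorant of $|\nabla p|$ that varies slowly at every point.

\begin{lemma}\label{lem:weight}
There is a function $w>0$ such that $\|w\|^2\le3\,\Inf(p)$ and, everywhere on $\Omega$,
\begin{equation}\label{eq:weight}
|\nabla p|\le w,\qquad|\nabla w|\le bw .
\end{equation}
\end{lemma}

\begin{proof}
For $j\ge1$ let
$$
S_j=\sum_{e_1,\dots,e_j}|D_{e_j}\cdots D_{e_1}p|^2 .
$$
Each function $D_{e_j}\cdots D_{e_1}p$ lies in $\Pi_d$. Hence \eqref{eq:bernstein} gives $\int S_{j+1}\,d\mu\le d\int S_j\,d\mu$, and so $\int S_j\,d\mu\le d^{j-1}\Inf(p)$. Define $w>0$ by
$$
w^2=\Inf(p)+\sum_{j\ge1}(2d)^{1-j}S_j .
$$
Then $\|w\|^2\le3\,\Inf(p)$. In particular $w$ is finite everywhere. Also $w^2\ge S_1=|\nabla p|^2$.

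The number $w(x)$ is the $\ell^2$ norm of a sequence whose entries are a constant and the numbers $(2d)^{(1-j)/2}D_{e_j}\cdots D_{e_1}p(x)$. The triangle inequality in $\ell^2$ gives
$$
|D_ew|^2\le\sum_{j\ge1}(2d)^{1-j}\sum_{e_1,\dots,e_j}|D_eD_{e_j}\cdots D_{e_1}p|^2 .
$$
Summing over $e$, we get $|\nabla w|^2\le\sum_{j\ge1}(2d)^{1-j}S_{j+1}\le2d\,w^2$.
\end{proof}

We fix this $w$. The next lemma will be applied with $(a,\beta)=(p,1)$ and with $(a,\beta)=(w,b)$.

\begin{lemma}\label{lem:form}
Let $a$ be a real function with $|\nabla a|\le\beta w$. Then for all $f,g$,
\begin{equation}\label{eq:form}
|\langle[L,a]f,g\rangle|\le\beta\Big(\|wf\|\,\|\nabla g\|+\|\nabla(wf)\|\,\|g\|+b\,\|wf\|\,\|g\|\Big).
\end{equation}
\end{lemma}

\begin{proof}
We have $\delta(af)=f(x)\,\delta a+a(y)\,\delta f$, and similarly for $ag$. By \eqref{eq:dirichlet},
$$
\langle[L,a]f,g\rangle=\int\Big(\delta(af)\,\overline{\delta g}-\delta f\,\overline{\delta(ag)}\Big)d\gamma
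=\int f(x)\,\delta a\,\overline{\delta g}\,d\gamma-\int\overline{g(x)}\,\delta a\,\delta f\,d\gamma .
$$
By the Schwarz inequality and \eqref{eq:dirichlet}, the first integral on the right has modulus at most $\beta\|wf\|\,\|\nabla g\|$. The second has modulus at most
$$
\left(\int\frac{|g(x)|^2}{w(x)^2}|\delta a|^2d\gamma\right)^{1/2}\left(\int w(x)^2|\delta f|^2d\gamma\right)^{1/2}.
$$
Here the first factor is at most $\beta\|g\|$. Since $w(x)\,\delta f=\delta(wf)-f(y)\,\delta w$, \eqref{eq:dirichlet} and \eqref{eq:weight} show that the second factor is at most $\|\nabla(wf)\|+b\|wf\|$.
\end{proof}

For an operator $T$ on $L^2(\mu)$ we define the seminorm
\begin{equation}\label{eq:seminorm}
\|T\|_*=\big\|[p,T]\,w^{-1}\big\| .
\end{equation}
In this notation, \eqref{eq:commutator} says that $\|W_R\|_*\ls1/R$.

\begin{theorem}\label{theo:resolvent}
If $\xi\in\CC$ and $\eta=\im\xi\ge B$, then
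\begin{equation}\label{eq:resolvent}
\big\|(L-\xi^2)^{-1}\big\|_*\le\frac4{|\xi|\,\eta^2}.
\end{equation}
\end{theorem}

\begin{proof}
Write $G=(L-\xi^2)^{-1}$ and $A=(L+|\xi|^2)^{1/2}$. For real $t$, both $|t-\xi|$ and $|t+\xi|$ are at least $\eta$, and the larger is at least $(t^2+|\xi|^2)^{1/2}$. Hence $|t^2-\xi^2|\ge\eta(t^2+|\xi|^2)^{1/2}$. This gives $\|G\|\le1/(\eta|\xi|)$ and, since $A^2G=I+(\xi^2+|\xi|^2)G$,
\begin{equation}\label{eq:spectral}
\|AG\|\le\frac1\eta,\qquad\|A^2G\|\le\frac{3|\xi|}\eta .
\end{equation}

As $b\le|\xi|$, the right side of \eqref{eq:form} is at most
$$
\frac\beta{|\xi|}\Big(|\xi|\,\|wf\|+\|\nabla(wf)\|\Big)\Big(|\xi|\,\|g\|+\|\nabla g\|\Big)\le\frac{2\beta}{|\xi|}\|A(wf)\|\,\|Ag\| .
$$
So under the hypothesis of Lemma~\ref{lem:form},
\begin{equation}\label{eq:formA}
\big\|A^{-1}[L,a]f\big\|\le\frac{2\beta}{|\xi|}\|A(wf)\| .
\end{equation}

Now let $f=Gu$. For any function $a$ we have $(L-\xi^2)(af)=au+[L,a]f$, that is,
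\begin{equation}\label{eq:resid}
af=G(au)+G[L,a]f .
\end{equation}
Take $a=w$ and apply $A$. By \eqref{eq:spectral} and \eqref{eq:formA},
$$
\|A(wf)\|\le\frac{\|wu\|}\eta+\frac{6b}\eta\|A(wf)\| .
$$
Since $\eta\ge12b$, it follows that $\|A(wf)\|\le2\|wu\|/\eta$. Finally, take $a=p$ in \eqref{eq:resid} to get
$$
\|[p,G]u\|=\|G[L,p]f\|\le\|AG\|\,\big\|A^{-1}[L,p]f\big\|\le\frac1\eta\cdot\frac2{|\xi|}\cdot\frac2\eta\,\|wu\| .\qedhere
$$
\end{proof}

\subsection{Estimates on multipliers}\label{sec:multiplier}

\begin{lemma}\label{lem:contour}
Let $h:\RR\to[B,\infty)$ be even, piecewise linear, $1$-Lipschitz, and equal to $B$ outside a bounded set. Let $\Phi$ be even and holomorphic in a neighborhood of $U=\{s+iv:|v|\le h(s)\}$, with $\Phi(\xi)=O(|\xi|^{-2})$ as $\xi\to\infty$ in $U$. Then
\begin{equation}\label{eq:contour}
\big\|\Phi(\sqrt L)\big\|_*\le2\int_\RR\frac{|\Phi(s+ih(s))|}{h(s)^2}\,ds .
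\end{equation}
\end{lemma}

\begin{proof}
Let $\Gamma$ be the upper boundary of $U$, oriented from left to right. Apply Cauchy's formula in $U$ at a real point $t$, and substitute $-\xi$ for $\xi$ on the lower boundary. The result is
$$
\Phi(t)=\frac1{\pi i}\int_\Gamma\frac{\xi\,\Phi(\xi)}{t^2-\xi^2}\,d\xi .
$$
Therefore $\Phi(\sqrt L)=(\pi i)^{-1}\int_\Gamma\xi\,\Phi(\xi)(L-\xi^2)^{-1}d\xi$. Now use \eqref{eq:resolvent}, $|d\xi|\le\sqrt2\,ds$, and $4\sqrt2/\pi<2$.
\end{proof}

\begin{lemma}\label{lem:Psi}
Let $R\ge B$.\\
{\rm (a)} If $\xi=R+B\tau+iv$ with $\tau\ge0$ and $|v|\le B$, then $|\Psi_R(\xi)|\ls(B/R)^2\exp(-e^\tau/8)$.\\
{\rm (b)} We have $\|\Psi_R(\sqrt L)\|_*\ls1/R$.
\end{lemma}

\begin{proof}
In part (a), $|R-\xi|\le B(1+\tau)$ and $|R+\xi|\le3R(1+\tau)$. Since $\cos1>1/2$,
$$
\re\cosh(\xi/B)=\cosh(R/B+\tau)\cos(v/B)\ge\tfrac14e^\tau\cosh(R/B).
$$
Thus $|\Psi_R(\xi)|\le9e\,(B/R)^2(1+\tau)^4\exp(-e^\tau/4)$, which implies (a).

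For (b), we use Lemma~\ref{lem:contour} with $h(s)=B+\max(R-|s|,0)$. Its decay hypothesis holds by (a) and evenness. By symmetry it is enough to consider $\xi=s+ih(s)$ with $s\ge0$.

If $s\le R$, then $|R-\xi|\le2h(s)$, $|R+\xi|\le3R$, and $|\cosh(\xi/B)|\le\cosh(s/B)\le\cosh(R/B)$. Hence $|\Psi_R(\xi)|\le36e^2h(s)^2/R^2$, and the interval $[0,R]$ contributes $\ls1/R$ to \eqref{eq:contour}. By (a), the half-line $s\ge R$ contributes $\ls B/R^2\le1/R$.
\end{proof}

To compare $\Psi_R(\sqrt L)$ with $W_R$, we need a bound for a single projection. It may be crude, as long as it does not depend on $n$ or on the marginals.

\begin{lemma}\label{lem:projection}
For every integer $m\ge4B^2$, we have $\|P_m\|_*\le(6m)^{4d+1}$.
\end{lemma}

\begin{proof}
The rational function
$$
\rho(\zeta)=\left(\frac{2m}{\zeta+m}\right)^{4d+1}\prod_{j=1}^{2d}\left(1-\frac{(\zeta-m)^2}{j^2}\right)
$$
equals $1$ at $m$, and vanishes at the other integers of $[m-2d,m+2d]$. For any function $\varphi$ on the nonnegative integers, \eqref{eq:band} gives
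$$
P_\ell\,[p,\varphi(L)]=\sum_{j\ge0,\ |j-\ell|\le d}\big(\varphi(j)-\varphi(\ell)\big)P_\ell\,p\,P_j .
$$
Apply this to $\rho$ and to the indicator of $\{m\}$. We find that $P_\ell[p,P_m]$ equals $P_\ell[p,\rho(L)]$ if $|\ell-m|\le d$, and vanishes otherwise. So $[p,P_m]$ is $[p,\rho(L)]$ followed by an orthogonal projection, and
$$
\|P_m\|_*\le\|\rho(L)\|_* .
$$

Let $\zeta=(s+iv)^2$ with $|v|\le B$. Since $B^2\le m/4$,
$$
|\zeta+m|\ge s^2+3m/4\ge1,\qquad|\zeta-m|\le s^2+5m/4\le2|\zeta+m| .
$$
Each of the $2d$ factors in the product is therefore at most $9|\zeta+m|^2$ in modulus, and
$$
|\rho(\zeta)|\le(6m)^{4d}\,\frac{2m}{s^2+3m/4}.
$$
Lemma~\ref{lem:contour}, with $\Phi(\xi)=\rho(\xi^2)$ and $h\equiv B$, now gives $\|\rho(L)\|_*\le16\sqrt m\,(6m)^{4d}/B^2\le(6m)^{4d+1}$.
\end{proof}

\subsection{Proofs of the theorems in Sections~\ref{sec:kernels}, \ref{sec:main} and \ref{sec:example}}\label{sec:mainproofs}

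\begin{proof}[Proof of Theorem~\ref{theo:commutator}]
Let $w$ be as in Lemma~\ref{lem:weight}. Since $C_1\ge4$, we have $R\ge B$. By \eqref{eq:Psi},
\begin{equation}\label{eq:split}
\|W_R\|_*\le\big\|\Psi_R(\sqrt L)\big\|_*+\sum_{m>4R^2}|\Psi_R(\sqrt m)|\,\|P_m\|_* .
\end{equation}
The first term is $\ls1/R$ by Lemma~\ref{lem:Psi}(b).

Let $m>4R^2$, and put $\theta=\sqrt m/(2B)$. Then
$$
\frac{\sqrt m-R}B\ge\theta\ge\frac RB\ge C_1\log(2d),\qquad m=1152\,d\,\theta^2 .
$$
By Lemma~\ref{lem:Psi}(a), $|\Psi_R(\sqrt m)|\ls\exp(-e^\theta/8)$. On the other hand,
$$
\log\big(m^2(6m)^{4d+1}\big)\le7d\log(6912\,d\,\theta^2)\le C_2d^2\theta ,
$$
where $C_2$ does not depend on $C_1$. Since $C_1\ge4$, we have $e^{\theta/2}\ge4d^2$, and so $e^\theta/8\ge d^2e^{\theta/2}/2$. Choose $C_1$ so large that $e^{\theta/2}\ge2C_2\theta$ for all $\theta\ge C_1\log2$. Then $e^\theta/8\ge C_2d^2\theta$, and Lemma~\ref{lem:projection} yields
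\begin{equation}\label{eq:tail}
\sum_{m>4R^2}|\Psi_R(\sqrt m)|\,\|P_m\|_*\ls\sum_{m>4R^2}m^{-2}\ls\frac1R .
\end{equation}
Together with \eqref{eq:split}, this proves \eqref{eq:commutator}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
By Appendix~\ref{sec:appendix}, we may assume that $\Omega$ is finite and that every point has positive mass. We may also assume that $p$ is nonconstant. Put
$$
R=\sqrt k/4,\qquad\varepsilon=\sqrt{\Inf(p)/k},\qquad C_0=4608\,C_1^2 .
$$
Then $R\ge C_1B\log(2d)$, $4R^2=k/4$ and $d\le k/4$. Let $\sigma$ be the law of $p$ under $\nu$ minus its law under $\mu$. This signed measure has finite support and total variation at most $2$. By \eqref{eq:quadrature}, it annihilates affine functions.

\medskip\noindent\emph{Step 1: the Poisson integral of $\sigma$.}
For $s>0$, let $\cP_s(t)=s/(\pi(t^2+s^2))$. We claim that
\begin{equation}\label{eq:poisson}
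\int_\RR|\cP_s*\sigma(t)|\,dt\ls\frac{\varepsilon^2}{s^2}.
\end{equation}
Let $z=t+is$, $u=1/(p-z)$, $g=W_Ru$ and $q=1-(p-z)g$. Then $g\in\Pi_{k/4}$ and $q\in\Pi_{k/2}$. By \eqref{eq:residual} and Theorem~\ref{theo:commutator}, $\|q\|^2\ls\|wu\|^2/k$. So \eqref{eq:weylbound} gives
$$
|\cP_s*\sigma(t)|=\frac1\pi\left|\im\int\frac{d\sigma(v)}{v-z}\right|\ls\frac1{ks}\int\frac{w^2}{(p-t)^2+s^2}\,d\mu .
$$
The weight $w$ does not depend on $z$. The integral of the right side over $t\in\RR$ is $\pi\|w\|^2/(ks^2)$, and \eqref{eq:poisson} follows.

\medskip\noindent\emph{Step 2: smoothing the test function.}
The kernel
$$
\kappa_s(t)=2\cP_s(t)-\cP_{2s}(t)=\frac{6s^3}{\pi(t^2+s^2)(t^2+4s^2)}
$$
is an even probability density with finite second moment, and $\kappa_s(t)=s^{-1}\kappa_1(t/s)$. Therefore, for all $t$,
\begin{equation}\label{eq:smoothing}
|F*\kappa_s(t)-F(t)|=\frac12\left|\int\big(F(t+h)-2F(t)+F(t-h)\big)\kappa_s(h)\,dh\right|\ls|F|_r\,s^r .
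\end{equation}
Put $J(s)=\int F*\kappa_s\,d\sigma$. Then
\begin{equation}\label{eq:start}
\left|\int F\,d\sigma-J(\varepsilon)\right|\ls|F|_r\,\varepsilon^r .
\end{equation}
The function $\kappa_s''$ is even and has integral zero. The computation in \eqref{eq:smoothing} therefore also gives $|(F*\kappa_s)''|\ls|F|_r\,s^{r-2}$. Since $r<2$, and $\sigma$ has finite support and annihilates affine functions, $J(s)\to0$ as $s\to\infty$.

\medskip\noindent\emph{Step 3: summing over scales.}
Let $\lambda_s=2\cP_s+\cP_{2s}$. From $\cP_s*\cP_{s'}=\cP_{s+s'}$ we get
$$
\kappa_s-\kappa_{2s}=2\cP_s-3\cP_{2s}+\cP_{4s}=\lambda_s-\kappa_s*\lambda_s .
$$
Put $f_s=\lambda_s*\sigma$. As $\sigma$ annihilates affine functions, Taylor's formula shows that $f_s(t)=O(t^{-4})$ as $|t|\to\infty$. The same is true of $\kappa_s$, and $F$ grows at most quadratically. So Fubini's theorem applies, and
$$
J(s)-J(2s)=\int F\,(f_s-\kappa_s*f_s)\,dt=\int(F-F*\kappa_s)\,f_s\,dt .
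$$
By \eqref{eq:poisson} and \eqref{eq:smoothing}, $|J(s)-J(2s)|\ls|F|_r\,\varepsilon^2s^{r-2}$. Summing over $s=2^j\varepsilon$, $j\ge0$, we obtain
$$
|J(\varepsilon)|\ls|F|_r\,\varepsilon^r\sum_{j\ge0}2^{-j(2-r)}\ls\frac{|F|_r\,\varepsilon^r}{2-r}.
$$
With \eqref{eq:start}, this proves \eqref{eq:main}. The case $r=1$ and \eqref{eq:bernstein} give \eqref{eq:wasserstein}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:lower}]
Let $m=\lfloor k/d\rfloor+1$, so that $k<md\le k+d\le2k$. Let $\nu$ be uniform on the set where $x_1\cdots x_{md}=1$. Since $md>k$, it is $k$-wise independent. Split the first $md$ coordinates into $m$ blocks of size $d$, let $y_j$ be the product of the coordinates in the $j$-th block, and put
$$
p=\frac{y_1+\dots+y_m}{\sqrt m},\qquad F(t)=\frac14m^{-r/2}\cos\left(\frac\pi2\big(m-\sqrt m\,t\big)\right).
$$
Then $\Var(p)=1$ and $\Inf(p)=d$. Moreover,
$$
|F(t+h)-2F(t)+F(t-h)|=4\sin^2(\pi\sqrt m\,h/4)\,|F(t)|\le m^{-r/2}\min(1,mh^2)\le|h|^r ,
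$$
and for $r=1$ the Lipschitz constant of $F$ is $\pi/8$. The number of indices $j$ with $y_j=-1$ is $(m-\sqrt m\,p)/2$. Hence $F(p)=\frac14m^{-r/2}x_1\cdots x_{md}$, and
$$
\Delta(F;p,\nu)=\frac14m^{-r/2}\ge\frac14\left(\frac d{2k}\right)^{r/2}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:prg}]
For (a), we use the standard construction. Let $\mathbb F$ be the field with $2^{\lceil\log_2n\rceil}$ elements. Evaluate a uniformly random polynomial over $\mathbb F$ of degree less than $k$ at $n$ distinct points, and keep one bit of each value. The output is $k$-wise independent, and the seed length is $k\lceil\log_2n\rceil$. Now choose $k$ according to Theorem~\ref{theo:main}.

For (b), let $N=\binom nd$, and suppose that the support of $\nu$ has at most $N/2$ points. The real linear combinations of the $N$ multilinear monomials of degree $d$ that vanish on this support form a space of dimension $M\ge N/2$. Let $\phi_1,\dots,\phi_M$ be an orthonormal basis of this space, and $K=\sum_j\phi_j^2$. Completing the basis shows that $K\le N$ everywhere. Also $\int K\,d\mu=M$, so $\int\sqrt K\,d\mu\ge M/\sqrt N$.

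Consider $p=M^{-1/2}\sum_j\pm\phi_j$, which has variance one. By Khintchine's inequality, the average of $|p(x)|$ over the signs is at least $\sqrt{K(x)/(3M)}$. For some choice of signs, then,
$$
\int|p|\,d\mu\ge\sqrt{\frac M{3N}}\ge\frac1{\sqrt6}>\frac25,\qquad\text{while}\qquad\int|p|\,d\nu=0 .
$$
So an $\epsilon$-generator with $\epsilon\le2/5$ must satisfy $2^s>N/2\ge(n/d)^d/2$.
\end{proof}

\appendix
\section{Reduction to finite spaces}\label{sec:appendix}

Assume that \eqref{eq:main} holds on finite product spaces in which every point has positive mass. Let $(\Omega,\mu)$ be arbitrary, and write $p=\sum_{|S|\le d}p_S$ with real $p_S\in L^2$. Approximate each $p_S$ in $L^2$ by finite real linear combinations of indicators of measurable rectangles in the coordinates of $S$. This gives $p^{(j)}\in\Pi_d$ with $\|p^{(j)}-p\|\to0$.

For each $j$, the sides of the rectangles generate a finite partition of each $\Omega_i$. Replace each coordinate by the cell that contains it, and discard the cells of $\mu_i$-measure zero, which are also null for the $i$-th marginal of $\nu$. The image of $\mu$ is a product measure on a finite space, and the image of $\nu$ is $k$-wise independent. The function $p^{(j)}$ becomes a polynomial of degree at most $d$ with the same total influence. Hence \eqref{eq:main} holds for $p^{(j)}$.

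Since $L$ is bounded, $\Inf(p^{(j)})\to\Inf(p)$. Since $k\ge2d$, \eqref{eq:quadrature} shows that $p^{(j)}\to p$ in $L^2(\nu)$ as well as in $L^2(\mu)$. The function $F$ is continuous and grows at most quadratically, so $F(p^{(j)})\to F(p)$ in $L^1(\nu)$ and in $L^1(\mu)$. Letting $j\to\infty$ gives \eqref{eq:main} for $p$.

\end{document}
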